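\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand\CC{\mathbb{C}}\newcommand\RR{\mathbb{R}}\newcommand\ZZ{\mathbb{Z}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\cC{\mathcal{C}}\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}\newcommand\cX{\mathcal{X}}
\DeclareMathOperator{\Tab}{Tab}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newenvironment{rem}{\medskip\noindent{\bf Remark.}}{\medskip}

\begin{document}
\title{An exact spectral gap for Young tableaux\\ of fixed shape and weight}
\author{Claude}
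\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heat-bath chain on semistandard tableaux whose shape is fixed and whose weight is fixed up to order. One step resamples the boxes containing two consecutive letters. With $n$ letters, we prove that the spectral gap is exactly $(1-\cos\frac\pi n)/(n-1)$, for every straight or skew shape and every weight outside an explicit exceptional family. In particular, the gap does not depend on the number of boxes. For real Gelfand--Tsetlin polytopes, among which are the eigenstep polytopes of tight frames, the same formula holds at every interior weight. The proof turns functions on tableaux into operators on a weight space and uses the relations between quadratic Casimir operators. As a consequence, for all weights, tableaux can be sampled and approximately counted in time polynomial in the binary length of the data.
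\end{abstract}

\section{Introduction}

This article is about random semistandard tableaux of given shape and weight. Let $n\geq2$, and let $\kappa\subset\lambda$ be partitions with at most $k$ parts such that no column of $\lambda/\kappa$ has more than $n$ boxes. For $\mu\in\ZZ^n$, let $\Tab(\mu)$ be the set of semistandard tableaux of shape $\lambda/\kappa$ in which the letter $t$ occurs $\mu_t$ times. Its cardinality $K(\mu)$ is a skew Kostka number. If $\kappa=\emptyset$, it is the multiplicity of the weight $\mu$ in the irreducible $\operatorname{GL}_n(\CC)$-module of highest weight $\lambda$.

Since $K(\mu)$ is symmetric in $\mu$, it is natural to treat all orderings of the weight together. Fix a non-increasing $\mu$ with $K(\mu)>0$, and set
$$
\cX=\big\{(w,T)\,:\,w\in S_n,\ T\in\Tab(\mu_{w(1)},\dots,\mu_{w(n)})\big\}.
$$
For $0<t<n$, the move $P_t$ exchanges $w(t)$ and $w(t+1)$ with probability $1/2$. It then refills the boxes containing $t$ or $t+1$ with these two letters, uniformly among the fillings that give an element of $\cX$. This is a random version of the Bender--Knuth involution \cite{BK}. The {\it heat-bath chain} is
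$$
P=\frac1{n-1}(P_1+\cdots+P_{n-1}).
$$
It is reversible for the uniform measure. Its {\it spectral gap} is $1$ minus its second largest eigenvalue.

For example, take $\kappa=\emptyset$, $\lambda=(4,2)$, $\mu=(3,2,1)$ and $w=\mathrm{id}$. The move $P_2$ replaces the first tableau below by any of the four, with equal probabilities:
$$
\begin{array}{cccc}1&1&1&2\\2&3\end{array}\qquad\quad
\begin{array}{cccc}1&1&1&3\\2&2\end{array}\qquad\quad
\begin{array}{cccc}1&1&1&2\\3&3\end{array}\qquad\quad
\begin{array}{cccc}1&1&1&3\\2&3\end{array}
$$

\noindent{\bf Problem 1.} Does the heat-bath chain mix rapidly? How does its spectral gap depend on the shape and the weight?

\medskip
Related chains are understood in some situations. For standard tableaux, adjacent transpositions mix rapidly, as they do on the linear extensions of any poset (see Wilson \cite{Wil}). When $\lambda/\kappa$ is a union of separated rows, $\Tab(\mu)$ is a set of contingency tables. For $0$--$1$ tables, rapid mixing of the swap chain was conjectured by Kannan, Tetali and Vempala and recently proved by Fu, Qin and Wang \cite{FQW}. Their proof goes through a sharp inequality for three rows, obtained from the exchangeability of the columns. A general shape has no such symmetry, and the entries in neighbouring rows constrain each other. We know of no earlier bound for Problem~1 that is valid for general shapes.

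To state our answer, let $\omega_t$ be the number of columns of $\lambda/\kappa$ with at least $t$ boxes. Thus $\omega=\lambda$ when $\kappa=\emptyset$. Set
$$
s_t=s_t(\mu)=\sum_{i\leq t}(\omega_i-\mu_i),\qquad 0\leq t\leq n.
$$
These integers are non-negative, and $s_0=s_n=0$. A {\it block} of $\mu$ is an interval $(r,r']=\{r+1,\dots,r'\}$, where $r<r'$ are consecutive zeros of $s$. We call the block {\it exceptional} if
$$
\mu_{r+1}=\cdots=\mu_{r'},\qquad s_{r+1}\geq2\qquad\text{and}\qquad s_{r'-1}\geq2.
$$
We call $\mu$ exceptional if one of its blocks is. A weight with distinct parts is never exceptional, and neither is $1^n$. If $s_1,\dots,s_{n-1}>0$, then $\mu$ can be exceptional only if all its parts are equal.

\begin{theo}\label{th:gap}
If $\mu$ is not exceptional, the spectral gap of the heat-bath chain is
$$
\frac{1-\cos(\pi/n)}{n-1}.
$$
\end{theo}

This is the gap of the walk performed by the permutation $w$ alone \cite{Bac}. The tableau therefore adds nothing to the relaxation time, however many rows and boxes it has. Theorem~\ref{th:rates} gives the same conclusion for arbitrary rates, in the spirit of Aldous' spectral gap conjecture, proved in \cite{CLR}.

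The operator $P$ is positive semidefinite, its gap is at least $2/n^3$, and $\#\cX\leq n!\,(\lambda_1+1)^{kn}$. Hence, from any initial state, the total variation distance to equilibrium is at most $\eta$ after
\begin{equation}\label{eq:mix}
O\Big(n^4\big(\log n+k\log(\lambda_1+1)\big)+n^3\log\eta^{-1}\Big)
\end{equation}
steps.

\bigskip
Tableaux are the integer points of Gelfand--Tsetlin polytopes, and the chain makes sense on the polytopes themselves (see Section~\ref{sec:real}). In that setting constant weights are allowed.

\begin{coro}\label{cor:real}
Let $\kappa$, $\lambda$ and $\mu$ be real, with $s_t(\mu)>0$ for $0<t<n$. The heat-bath chain on real Gelfand--Tsetlin patterns has spectral gap $(1-\cos\frac\pi n)/(n-1)$.
\end{coro}

For $\kappa=\emptyset$, $\lambda=(n/k,\dots,n/k)$ and $\mu=1^n$, with $k<n$, we get the eigenstep polytope of the unit norm tight frames of $n$ vectors in $\CC^k$. Faldet and Shonkwiler \cite[Section~6]{FS} ask for a better way to sample this polytope than rejection or hit-and-run. Corollary~\ref{cor:real} provides a chain that updates at most $k$ coordinates at a time and has relaxation time at most $n^3/2$ for every $k$.

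\bigskip
Theorem~\ref{th:gap} also has an algorithmic consequence, which covers the exceptional weights as well.

\begin{coro}\label{cor:algo}
Let $\kappa,\lambda,\mu$ be written in binary, with $K(\mu)>0$, and let $0<\eta<1$. In time polynomial in the length of the input and in $\log\eta^{-1}$, one can sample from $\Tab(\mu)$ within total variation distance $\eta$ of the uniform law. In time polynomial in the length of the input and in $\eta^{-1}$, one can compute a number that lies between $(1-\eta)K(\mu)$ and $(1+\eta)K(\mu)$ with probability at least $3/4$.
\end{coro}

For comparison, the exact computation of Kostka numbers is $\#P$-complete \cite{Nar}, and Leake and Zhang \cite{LZ} approximate them deterministically within a simply exponential factor. Samplers and approximation schemes were recently obtained by other methods for contingency tables \cite{OAI} and for common bases of two matroids \cite{OAI2,CL}.

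\bigskip
The proof of Theorem~\ref{th:gap} has three steps. We view a function on $\cX$ as a family of operators on a single weight space, each diagonal in its own Gelfand--Tsetlin basis. We prove an inequality for three letters at the level of operators (Section~\ref{sec:three}). We then show that only scalars commute with all the quadratic Casimir operators on this weight space (Section~\ref{sec:irred}). The passage from three letters to $n$ letters is a known argument on angles between subspaces \cite{Kna,Cap,Kas}.

\begin{rem}
We do not determine the gap of the discrete chain at exceptional weights. The irreducibility statement of Section~\ref{sec:irred} can be false there; see Section~\ref{sec:questions}.
\end{rem}

\section{Generalities on the sets $\Tab(\mu)$}
\label{sec:gen}

Write $[t]=\{1,\dots,t\}$. Let $\varepsilon_1,\dots,\varepsilon_n$ be the canonical basis of $\RR^n$ and $\alpha_t=\varepsilon_t-\varepsilon_{t+1}$. All weights have sum $|\lambda|-|\kappa|$. For any weight $\nu$, non-increasing or not, define $s_t(\nu)$ as above and set $D(\nu)=\sum_ts_t(\nu)$.

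A tableau $T$ is the same thing as a {\it pattern} $\kappa=\lambda^0\subset\lambda^1\subset\cdots\subset\lambda^n=\lambda$, where $\lambda^t/\lambda^{t-1}$ is the set of boxes containing $t$. The conditions are
\begin{equation}\label{eq:inter}
\lambda^t_r\geq\lambda^{t-1}_r\geq\lambda^t_{r+1}.
\end{equation}
By convention, parts of index $r\leq0$ are $+\infty$ and parts of index $r>k$ are $0$. Once the other partitions are fixed, $\lambda^t$ ranges over the box $l_{t,r}\leq\lambda^t_r\leq u_{t,r}$ ($r\in[k]$), where
$$
l_{t,r}=\max(\lambda^{t-1}_r,\lambda^{t+1}_{r+1}),\qquad
u_{t,r}=\min(\lambda^{t-1}_{r-1},\lambda^{t+1}_r).
$$
We have $\sum_r(l_{t,r}+u_{t,r})=|\lambda^{t-1}|+|\lambda^{t+1}|$. So the reflection of this box in its centre exchanges the numbers of letters $t$ and $t+1$. It is the Bender--Knuth involution.

Call {\it $t$-class} a subset of $\cX$ obtained by fixing the set $w[i]=\{w(1),\dots,w(i)\}$ and the partition $\lambda^i$ for every $i\neq t$. By the involution, the two possible values of $w$ occur equally often in a $t$-class. Hence $P_t$ is the orthogonal projection onto the functions that are constant on $t$-classes.

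Let $T^+$ be the tableau whose columns are all filled with $1,2,3,\dots$ from the top. Its weight is $\omega$, and its pattern is $\lambda^{+,t}_r=\min(\lambda_r,\kappa_{r-t})$. A tableau of weight $\nu$ satisfies
\begin{equation}\label{eq:top}
\lambda^t\subset\lambda^{+,t},\qquad |\lambda^{+,t}|-|\lambda^t|=s_t(\nu).
\end{equation}
In particular $\lambda^r=\lambda^{+,r}$ whenever $s_r=0$. Thus $\Tab(\mu)$ is a product over the blocks $(r,r']$ of sets of tableaux of shapes $\lambda^{+,r'}/\lambda^{+,r}$. Each factor has a single block.

\begin{lemma}\label{lem:room}
Let $T\neq T^+$ be a tableau of weight $\nu$. There exist $0<t<n$ and $r\in[k]$ such that
$u_{t,r}-\lambda^t_r\geq D(\nu)/(nk)^2>0$.
\end{lemma}

\begin{proof}
Set $g_{t,r}=\lambda^{+,t}_r-\lambda^t_r$ and $\rho_{t,r}=u_{t,r}-\lambda^t_r$. For $0<t<n$, the number $u_{t,r}$ is the entry of the pattern at a position $(t',r')$ equal to $(t-1,r-1)$ or $(t+1,r)$. Since $\lambda^{+,t}_r\leq\lambda^{+,t'}_{r'}$, we get $g_{t,r}\leq\rho_{t,r}+g_{t',r'}$. We iterate this inequality. The quantity $t-2r$ increases at each step, so no position is visited twice. The process ends at $t=0$ or $t=n$, where $g$ vanishes. Hence each $g_{t,r}$ is at most $nk\max\rho$, and $D(\nu)=\sum g_{t,r}\leq(nk)^2\max\rho$.
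\end{proof}

Finally, let $h_t(T)$ be the maximum, over $r\geq0$, of the number of letters $t+1$ in the rows of index $\leq r$ minus the number of letters $t$ in the rows of index $<r$. It is the number of times that the $t$-th crystal raising operator can be applied to $T$ (see \cite{BS}). Crystal strings are symmetric under the exchange of $\nu_t$ and $\nu_{t+1}$. Therefore
\begin{equation}\label{eq:crystal}
K(\nu+\delta\alpha_t)=\#\{T\in\Tab(\nu)\,:\,h_t(T)\geq\delta\}
\qquad\text{if }\nu_t\geq\nu_{t+1}\text{ and }\delta\geq0.
\end{equation}

\section{The Gelfand--Tsetlin model}
\label{sec:model}

Let $I_0$ be an ordered set of $k$ indices and $I=I_0\sqcup[n]$. Denote by $e_{xy}$ ($x,y\in I$) the standard basis of $\gl_I=\gl_{k+n}(\CC)$. Let $V$ be the irreducible module of highest weight $(\lambda,0^n)$, with a Hermitian product such that $e_{xy}^*=e_{yx}$. Let $W\subset V$ be the space of highest weight vectors of weight $\kappa$ for $\gl_{I_0}$. The algebra $\gl_{[n]}$ acts on $W$, and we denote its weight spaces by $W_\nu$. Every $e_{xx}$ acts on $W_\nu$ as a scalar.

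For $S\subset[n]$ and a partition $\xi$, let $\pi(S,\xi)$ be the orthogonal projector onto the $\xi$-isotypic component of $V$ for $\gl_{I_0\cup S}$. It preserves each $W_\nu$. We use the following classical facts about Gelfand--Tsetlin bases.

\begin{theo}[see {\cite[Section~2]{Mol}}]\label{th:GT}
\leavevmode
\begin{enumerate}
\item Fix $w\in S_n$. As $T$ runs over $\Tab(\nu_{w(1)},\dots,\nu_{w(n)})$, the operators $p_{w,T}=\prod_t\pi(w[t],\lambda^t)$ on $W_\nu$ are mutually orthogonal projectors of rank one, with sum the identity.
\item Let $v_T$ span the image of $p_{\mathrm{id},T}$. Then $e_{t,t+1}v_T$ is a linear combination, with all coefficients nonzero, of the $v_{T'}$ such that $T'$ is a tableau obtained from $T$ by adding one box to $\lambda^t$.
\end{enumerate}
\end{theo}

For $S\subset[n]$ and distinct $i,j\in[n]$, consider the self-adjoint operators
$$
A_S=\frac12\sum_{x,y\in I_0\cup S}e_{xy}e_{yx},\qquad
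\Omega_{ij}=\frac12(e_{ij}e_{ji}+e_{ji}e_{ij}).
$$
They preserve each $W_\nu$. We abbreviate $S\cup\{i\}$ to $Si$, and so on. Directly from the definition,
\begin{equation}\label{eq:second}
A_{Sij}-A_{Si}-A_{Sj}+A_S=\Omega_{ij}\qquad(i,j\notin S).
\end{equation}
As $A_S$ is a Casimir operator of $\gl_{I_0\cup S}$, it commutes with $e_{ij}$ when $i$ and $j$ are both in $S$ or both outside $S$. It also commutes with $A_{S'}$ when $S'\subset S$.

The {\it content} of a box is its column index minus its row index. On the $\xi$-isotypic component, $A_S$ acts as the scalar
\begin{equation}\label{eq:content}
\tfrac12(k+\#S)\,|\xi|+(\text{sum of the contents of the boxes of }\xi).
\end{equation}

We endow $\End(W_\mu)$ with the product $\langle Y,Z\rangle=\tr(Y^*Z)$. If $R$ is self-adjoint, so is $\ad R=[R,\cdot\,]$. Set
$$
\cC(\mu)=\{Y\in\End(W_\mu)\,:\,[A_S,Y]=0\text{ for all }S\subset[n]\}.
$$
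Permutation matrices permute the operators $A_S$. So the dimension of $\cC(\mu)$ does not depend on the order of the parts of $\mu$.

\section{The case of three letters}
\label{sec:three}

The vertices of the Petersen graph are the ten pairs in a set of five elements. Two pairs $d,d'$ are adjacent, written $d\sim d'$, when they are disjoint. The adjacency matrix has eigenvalue $3$ on the constant vectors, and its other eigenvalues are $1$ and $-2$. Below, sums over $d\sim d'$ are over ordered pairs.

\begin{lemma}\label{lem:petersen}
Let $\cE$ be a finite-dimensional Hilbert space. Let $(a_d)$ be self-adjoint operators on $\cE$, indexed by the vertices of the Petersen graph, such that
$$
a_da_{d'}=a_{d'}a_d\ \text{ if }d\sim d',\qquad
a_d=\sum_{d'\,:\,d'\sim d}a_{d'},\qquad
\bigcap_d\ker a_d=0.
$$
Let $(F_d)$ be vectors of $\cE$ such that $a_{d'}F_d=0$ whenever $d\sim d'$. Then
$$
q(F):=\sum_{d\sim d'}\langle F_d,F_{d'}\rangle-\sum_d\|F_d\|^2\leq0.
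$$
\end{lemma}

\begin{proof}
In view of the eigenvalues above, $q$ is non-positive on the families of vectors with sum zero.

Write $|a_d|=(a_d^2)^{1/2}$. The operator $\sum_d|a_d|$ is positive definite. So there is $Y\in\cE$ such that the vectors $G_d=|a_d|Y$ satisfy $\sum_d(F_d+G_d)=0$. Hence $q(F+G)\leq0$.

The vector $F_d$ is killed by $a_{d'}$ for $d'\sim d$, and therefore by $a_d$. It is thus orthogonal to $G_d$ and to each $G_{d'}$ with $d'\sim d$. This gives $q(F+G)=q(F)+q(G)$.

Finally $\sum_d|a_d|^2=\sum_{d\sim d'}a_da_{d'}$, so that
$$
q(G)=\sum_{d\sim d'}\big\langle Y,\,(|a_d||a_{d'}|-a_da_{d'})Y\big\rangle.
$$
Each term is non-negative, since $a_d$ and $a_{d'}$ are simultaneously diagonalizable. Hence $q(F)\leq0$.
\end{proof}

\begin{rem}
The form $q$ comes from the intersection form of the ten boundary curves of $\overline M_{0,5}$. The lemma is modelled on the Bogomolov--Gieseker inequality for parabolic Higgs bundles \cite{Moc}, in the case of a trivial bundle with small weights. The relation between tableaux and coverings of $\overline M_{0,n}$ is due to Speyer \cite{Spe}. Our proofs use neither result.
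\end{rem}

We now define operator analogues of the moves $P_t$. Let $\tau_t$ be the transposition $(t,t+1)$. Let $\cH$ be the space of families $Y=(Y_w)_{w\in S_n}$ in $\End(W_\mu)$ such that $Y_w$ commutes with $A_{w[i]}$ for all $0\leq i\leq n$. Its norm is given by $\|Y\|^2=\sum_w\|Y_w\|^2$. Set
$$
\cH_t=\{Y\in\cH\,:\,Y_w=Y_{w\tau_t}\text{ for all }w\},
$$
and let $\Pi_t$ be the orthogonal projection of $\cH$ onto $\cH_t$. The intersection of all the $\cH_t$ consists of the constant families with value in $\cC(\mu)$.

\begin{prop}\label{prop:angle}
\leavevmode
\begin{enumerate}
\item If $|t-t'|\geq2$, then $\Pi_t$ and $\Pi_{t'}$ commute.
\item If $f\in\cH_{t+1}$ and $g\in\cH_t$ are orthogonal to $\cH_t\cap\cH_{t+1}$, then $|\langle f,g\rangle|\leq\frac12\|f\|\,\|g\|$.
\end{enumerate}
\end{prop}

\begin{proof}
The component $(\Pi_tY)_w$ is the orthogonal projection of $\frac12(Y_w+Y_{w\tau_t})$ onto the commutant of $A_{w[t]}$ and $A_{w\tau_t[t]}$. Indeed, these two operators commute with $A_{w[i]}$ for $i\neq t$, so this projection preserves the other conditions defining $\cH$. If $|t-t'|\geq2$, the two operators do not change when $w$ is replaced by $w\tau_{t'}$. They also commute with the two operators attached to $t'$, because the index sets are nested. The first assertion follows.

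For the second one, it suffices by rescaling to prove
\begin{equation}\label{eq:quarter}
\re\langle f,g\rangle\leq\tfrac14\big(\|f\|^2+\|g\|^2\big).
\end{equation}
We may work on one coset $w\langle\tau_t,\tau_{t+1}\rangle$ at a time. Set $S=w[t-1]$, and name $1,2,3$ the letters $w(t),w(t+1),w(t+2)$. The coset consists of the six orderings $(i,j,l)$ of these letters. Let $\cE\subset\End(W_\mu)$ be the commutant of the $A_{w[r]}$ with $r\neq t,t+1$. These include $A_S$ and $A_{S123}$.

To the ten pairs in $\{0,1,2,3,\infty\}$ attach the operators
$$
R_{0i}=A_{Si},\qquad R_{i\infty}=A_{Sjl},\qquad R_{jl}=\Omega_{jl},\qquad
R_{0\infty}=\Omega_{12}+\Omega_{13}+\Omega_{23},
$$
where $\{i,j,l\}=\{1,2,3\}$. They commute with the operators defining $\cE$, so $a_d=\ad R_d$ acts on $\cE$. Operators attached to disjoint pairs commute. This follows from Section~\ref{sec:model} and from the fact that $R_{0\infty}$ differs on $W_\mu$ by a scalar from a Casimir operator of $\gl_{\{1,2,3\}}$. By \eqref{eq:second},
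\begin{align*}
R_{j\infty}+R_{l\infty}+R_{jl}&=R_{0i}+A_{S123},\\
R_{0j}+R_{0l}+R_{jl}&=R_{i\infty}+A_S,\\
R_{0i}+R_{i\infty}+R_{0\infty}&=R_{jl}+A_S+A_{S123}.
\end{align*}
Together with the definition of $R_{0\infty}$, this gives $a_d=\sum_{d'\sim d}a_{d'}$ on $\cE$ for all ten vertices.

On our coset, $f$ depends only on the first letter $i$. Its value $f_i\in\cE$ commutes with $A_{Si}$, $A_{Sij}$ and $A_{Sil}$, hence with $\Omega_{jl}$ by \eqref{eq:second}. So $f_i$ is killed by $a_d$ for the three neighbours $d$ of $\{0,i\}$. In the same way, $g$ depends only on the last letter $l$, and its value $g_l$ is killed by $a_d$ for the three neighbours of $\{l,\infty\}$. On the coset,
$$
\langle f,g\rangle=\sum_{i\neq l}\langle f_i,g_l\rangle,\qquad
\|f\|^2=2\sum_i\|f_i\|^2,\qquad\|g\|^2=2\sum_l\|g_l\|^2.
$$

Let $\cE_0=\bigcap_d\ker a_d$. We prove \eqref{eq:quarter} separately for the components in $\cE_0^\perp$ and in $\cE_0$. In $\cE_0^\perp$, it is Lemma~\ref{lem:petersen} applied to $F_{0i}=f_i$, $F_{l\infty}=g_l$, and $F_d=0$ at the four remaining vertices. The restriction of $\cH_t\cap\cH_{t+1}$ to the coset consists of the constant families with value in $\cE_0$. So the components in $\cE_0$ satisfy $f_1+f_2+f_3=0$. For them $\langle f,g\rangle=-\sum_i\langle f_i,g_i\rangle$, and \eqref{eq:quarter} follows from $|\langle f_i,g_i\rangle|\leq\frac12(\|f_i\|^2+\|g_i\|^2)$.
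\end{proof}

\section{An irreducibility result}
\label{sec:irred}

This section is devoted to the following statement. For straight shapes, the irreducibility of weight spaces under the operators $\Omega_{ij}$ was studied by Millson and Toledano Laredo \cite{MTL}, following a question of Knutson and Procesi.

\begin{prop}\label{prop:irred}
If $\mu$ is non-increasing, $K(\mu)>0$ and $\mu$ is not exceptional, then $\cC(\mu)$ consists of scalars.
\end{prop}

The idea is to move $\mu$ towards $\omega$ one root at a time. Lemmas~\ref{lem:extend} and~\ref{lem:kill} show that $\dim\cC(\mu)$ does not decrease on the way. Lemma~\ref{lem:path} shows that exceptional weights can be avoided, and Lemma~\ref{lem:end} treats the weights at which the process stops.

\begin{lemma}\label{lem:extend}
Assume that $\mu_i>\mu_j$, and set $\alpha=\varepsilon_i-\varepsilon_j$. There is a linear map $\cC(\mu)\to\cC(\mu+\alpha)$, $Y\mapsto Y'$, such that $Y'e_{ij}=e_{ij}Y$ on $W_\mu$.
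\end{lemma}

\begin{proof}
This is the Wigner--Eckart argument. Set $m=\mu_i-\mu_j>0$. Under the algebra $\mathfrak{sl}_2$ generated by $e_{ij}$ and $e_{ji}$, decompose
$$
\bigoplus_{d\in\ZZ}W_{\mu+d\alpha}=\bigoplus_{\ell\equiv m\ (2)}M_\ell\otimes L_\ell,
$$
where $L_\ell$ is the space of forms of degree $\ell$ in $z_1,z_2$. Using monomials, identify $W_\mu$ with $\bigoplus_{\ell\geq m}M_\ell$ and $W_{\mu+\alpha}$ with $\bigoplus_{\ell\geq m+2}M_\ell$.

By \eqref{eq:second}, $Y$ commutes with $\Omega_{ij}$, which acts on $M_\ell\subset W_\mu$ as $(\ell(\ell+2)-m^2)/4$. So $Y=\bigoplus_{\ell\geq m}Y_\ell$. Set $Y'=\bigoplus_{\ell\geq m+2}Y_\ell$. Then $Y'e_{ij}=e_{ij}Y$. Moreover, if an $\mathfrak{sl}_2$-equivariant operator commutes with $Y$, it commutes with $Y'$. This applies to $A_S$ and $A_{Sij}$, for $i,j\notin S$.

It remains to treat $A_{Si}$ and $A_{Sj}$. For $a,b\in\{i,j\}$, set $U_{ab}=\sum_{x\in I_0\cup S}e_{ax}e_{xb}$. On each weight space, $A_{Sa}-A_S$ differs from $U_{aa}$ by a scalar. So $Y$ commutes with $U_{ii}$ and $U_{jj}$, and we need the same for $Y'$. The sum $U_{ii}+U_{jj}$ is equivariant. The difference $U=U_{ii}-U_{jj}$ transforms, together with $U_{ij}$ and $U_{ji}$, as the adjoint representation. By the Clebsch--Gordan rule, the component of $U$ from $M_\ell\otimes L_\ell$ to $M_{\ell'}\otimes L_{\ell'}$ vanishes unless $\ell'-\ell$ is $2$, $0$ or $-2$. In these three cases it has the form $u_{\ell'\ell}\otimes\theta$, with respectively
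$$
\theta=z_1z_2,\qquad\theta=z_1\partial_1-z_2\partial_2,\qquad\theta=\partial_1\partial_2.
$$
If $\ell,\ell'\geq m$, then $\theta$ does not kill the monomial of weight $m$. In the middle case this uses $m\neq0$. Hence $[Y,U]=0$ implies $Y_{\ell'}u_{\ell'\ell}=u_{\ell'\ell}Y_\ell$ for all $\ell,\ell'\geq m$, and so $[Y',U]=0$.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $\mu$ be non-increasing and $0<p<n$. Let $N\subset W_\mu$ be a nonzero subspace, stable under all the $A_S$. If $e_{p,p+1}N=0$, then $s_p(\mu)=0$.
\end{lemma}

\begin{proof}
In this proof $a$ and $b$ denote indices with $1\leq a\leq p<b\leq n$.

{\it Step 1: every $e_{ab}$ kills $N$.} By \eqref{eq:second}, $N$ is stable under all products $e_{ij}e_{ji}$ with $i,j\in[n]$. Let $v\in N$ and $p'=p+1$. For $a<p$,
$$
0=e_{pp'}e_{pa}e_{ap}v=-e_{pa}e_{ap'}v.
$$
For the $\mathfrak{sl}_2$ attached to $(a,p)$, the vector $e_{ap'}v$ has weight $\mu_a+1-\mu_p>0$. The lowering operator $e_{pa}$ is injective on such vectors, so $e_{ap'}v=0$. Next, for $b>p'$,
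$$
0=e_{ap'}e_{bp'}e_{p'b}v=e_{bp'}e_{ab}v.
$$
Since $\mu_{p'}-\mu_b+1>0$, the same argument gives $e_{ab}v=0$.

{\it Step 2: a larger family of operators kills $N$.} Let $E^d_{xy}$ be the entries of the $d$-th power of the matrix $(e_{xy})_{x,y\in I}$, for $d\geq1$. These are the elements used in Olshanski's centralizer construction (see \cite{MolY}). They satisfy
\begin{equation}\label{eq:adj}
[e_{xy},E^d_{zz'}]=\delta_{yz}E^d_{xz'}-\delta_{xz'}E^d_{zy}.
\end{equation}
In particular $E^d_{ij}$ preserves $W$ when $i,j\in[n]$. Set $B_i=E^2_{ii}$. From \eqref{eq:adj} we get
\begin{align}
[B_i,E^d_{ab}]-(\delta_{ia}-\delta_{ib})E^{d+1}_{ab}
&=E^d_{ib}e_{ai}-e_{ib}E^d_{ai}\label{eq:B1}\\
&=e_{ai}E^d_{ib}-E^d_{ai}e_{ib}.\label{eq:B2}
\end{align}
On $W_\mu$, the operator $B_a$ differs from $A_{[n]}-A_{[n]\setminus\{a\}}$ by a scalar, so it preserves $N$. Using \eqref{eq:B2} with $i=a$ and induction on $d$, we see that $N$ is contained in
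$$
\widetilde N=\{v\in W\,:\,E^d_{ab}v=0\text{ for all }d\geq1\text{ and all }a\leq p<b\}.
$$

{\it Step 3: stability of $\widetilde N$.} This space is the sum of its weight spaces. By \eqref{eq:adj}, it is stable under $e_{ij}$ when $i,j\leq p$ or $i,j>p$. It is stable under every $B_i$, by \eqref{eq:B2} if $i\leq p$ and by \eqref{eq:B1} if $i>p$. On each weight space of $\widetilde N$, the product $e_{ab}e_{ba}=e_{ba}e_{ab}+e_{aa}-e_{bb}$ is a scalar. Since
$$
A_{[t]}-A_{[t-1]}=B_t-\sum_{j>t}e_{tj}e_{jt}+\text{scalar}
$$
on each weight space, and $A_\emptyset$ is a scalar on $W$, the space $\widetilde N$ is stable under all the $A_{[t]}$.

{\it Step 4.} Among the weights $\nu$ of $\widetilde N$ with $s_p(\nu)=s_p(\mu)$, choose one with $D(\nu)$ minimal. Then every $e_{t,t+1}$ kills $\widetilde N_\nu$: by minimality if $t\neq p$, and by definition if $t=p$. Let $v=\sum x_Tv_T$ be a common eigenvector of the $A_{[t]}$ in $\widetilde N_\nu$.

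By \eqref{eq:content}, the sum of the contents of $\lambda^t$ is the same for all $T$ with $x_T\neq0$. The removable boxes of a partition have distinct contents. So two different such $T$ cannot yield the same tableau when a box is added to $\lambda^t$. By Theorem~\ref{th:GT}, there is no cancellation in $e_{t,t+1}v$. Hence, if $x_T\neq0$, no box can be added to any $\lambda^t$. Lemma~\ref{lem:room} gives $T=T^+$. Thus $\nu=\omega$, and $s_p(\mu)=s_p(\omega)=0$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $\mu$ be as in Proposition~\ref{prop:irred}, and assume that $\mu$ is non-constant on some block. There exists $p$ such that $\mu_p>\mu_{p+1}$, $s_p>0$, and the non-increasing rearrangement $\mu'$ of $\mu+\alpha_p$ satisfies $s_t(\mu')\geq0$ for all $t$ and is not exceptional.
\end{lemma}

\begin{proof}
Since $\omega$ is non-increasing,
\begin{equation}\label{eq:concave}
s_{t-1}+s_{t+1}\leq2s_t\qquad\text{whenever }\mu_t=\mu_{t+1}.
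\end{equation}
Let $(r,r']$ be a block on which $\mu$ is not constant. Let $J_1<\cdots<J_m$ be the level sets of $\mu$ in it, so that $m\geq2$. If $r>0$ then $\mu_r\geq\omega_r\geq\omega_{r+1}>\mu_{r+1}$. Similarly $\mu_{r'}>\mu_{r'+1}$ if $r'<n$. So the $J_i$ are level sets of $\mu$ on all of $[n]$.

We first try $p=\max J_1$. With $a=\min J_1$ and $b=\max J_2$, we have $\mu'=\mu+\varepsilon_a-\varepsilon_b$. The numbers $s'_t=s_t(\mu')$ equal $s_t-1\geq0$ for $a\leq t<b$, and $s_t$ otherwise. Suppose that $(x,y]$ is an exceptional block of $\mu'$. It is contained in $(r,r']$, it has at least two elements, and $x<b$. As $\mu'$ is constant on it, there are three cases.
\begin{itemize}
\item $(x,y]\subset J_1\setminus\{a\}$. Then $s_x=1$ and $\mu_x=\mu_{x+1}$. By \eqref{eq:concave}, $s'_{x+1}=s_{x+1}-1\leq1$, a contradiction.
\item $(x,y]\subset J_2\setminus\{b\}$. Then $s_y=1$ and $\mu_y=\mu_{y+1}$. By \eqref{eq:concave}, $s'_{y-1}\leq1$, a contradiction.
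\item $m=3$ and $(x,y]=\{b\}\cup J_3$. Then $s_{b-1}=1$ and $s_b\geq2$. If $b-1$ were in $J_2$, we would have $s_{b-2}\geq1$, against \eqref{eq:concave}. So $J_2=\{b\}$.
\end{itemize}
Our first choice can therefore fail only if $m=3$, $J_2=\{b\}$, $s_{b-1}=1$ and $s_b\geq2$. By the mirror argument, the choice $p=\max J_{m-1}$ can fail only if $m=3$, $J_2=\{b\}$, $s_b=1$ and $s_{b-1}\geq2$. So one of the two choices works.
\end{proof}

\begin{lemma}\label{lem:end}
Proposition~\ref{prop:irred} holds when $\mu$ is constant on each of its blocks.
\end{lemma}

\begin{proof}
Consider a block $(r,r']$ with at least two elements, on which $\mu$ takes the value $m$. Its letters fill the shape $\lambda^{+,r'}/\lambda^{+,r}$. This shape has $\omega_{r+1}$ non-empty columns. Among them, $\omega_{r'}$ are full, in the sense that they contain every letter of the block. As the block is not exceptional, one of the following holds.
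\begin{itemize}
\item[(a)] $\omega_{r+1}=m+1$. Each letter $t$ of the block is absent from exactly one non-empty column, say $c_t$.
\item[(b)] $\omega_{r'}=m-1$. Each letter $t$ of the block occurs in exactly one non-full column, say $c_t$.
\end{itemize}
Fix one of these descriptions for each such block. A tableau $T\in\Tab(\mu)$ is determined by the $c_t$, and the multiset of the $c_t$ in each block does not depend on $T$.

Given $\lambda^{t-1}$, the content of the first box of column $c$ outside $\lambda^{t-1}$ is strictly increasing in $c$. So $\lambda^{t-1}$ and the sum of the contents of $\lambda^t$ determine $c_t$. By \eqref{eq:content} and induction on $t$, the eigenvalues of the $A_{[t]}$ separate the vectors $v_T$. Any $Y\in\cC(\mu)$ is thus diagonal, say $Yv_T=y_Tv_T$.

Let $t$ and $t+1$ be in the same block, with $c_t<c_{t+1}$ in case (a), or $c_t>c_{t+1}$ in case (b). Then exactly one letter $t$ has no $t+1$ in its column, and exactly one letter $t+1$ has no $t$ in its column. The latter lies to the left of the former, so they are in different rows. Changing either of these two letters into the other, or both, keeps the filling semistandard. Exchanging them gives a tableau $T'$ in which $c_t$ and $c_{t+1}$ are swapped.

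By Theorem~\ref{th:GT}, $e_{t,t+1}v_T$ and $e_{t,t+1}v_{T'}$ are nonzero multiples of the same basis vector. So $\langle v_{T'},e_{t+1,t}e_{t,t+1}v_T\rangle\neq0$. As $Y$ commutes with $e_{t+1,t}e_{t,t+1}$, we get $y_T=y_{T'}$. Such swaps sort the $c_t$ in each block, and hence lead from every $T$ to one and the same tableau. Thus $Y$ is a scalar.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irred}]
We use induction on $D(\mu)$. By Lemma~\ref{lem:end}, we may assume that $\mu$ is non-constant on some block. Take $p$ and $\mu'$ as in Lemma~\ref{lem:path}, and consider the map $\cC(\mu)\to\cC(\mu+\alpha_p)$ of Lemma~\ref{lem:extend}. If $Y'=0$, the image of $Y$ is stable under the $A_S$ and killed by $e_{p,p+1}$. Since $s_p>0$, Lemma~\ref{lem:kill} gives $Y=0$. So the map is injective, and in particular $K(\mu')>0$. As $D(\mu')<D(\mu)$, we conclude that $\dim\cC(\mu)\leq\dim\cC(\mu')=1$.
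\end{proof}

\section{The case of $n$ letters}

\subsection{Computation of the spectral gap}

Let $c_1,\dots,c_{n-1}$ be positive rates. Let $\gamma$ be the smallest positive eigenvalue of the $n\times n$ matrix $\frac12\sum_tc_t\alpha_t\alpha_t^{\mathsf T}$. It is the spectral gap of the random walk on the path $[n]$ that crosses the edge $\{t,t+1\}$ at rate $c_t/2$. If all the $c_t$ are equal to $1$, then $\gamma=1-\cos(\pi/n)$. So Theorem~\ref{th:gap} is a particular case of the following statement.

\begin{theo}\label{th:rates}
If $\mu$ is not exceptional, the kernel of $\sum_tc_t(1-P_t)$ consists of the constant functions on $\cX$, and its smallest positive eigenvalue is $\gamma$.
\end{theo}

\begin{proof}
For $z\in\RR^n$, consider the function $(w,T)\mapsto z_{w^{-1}(1)}$. On these functions $1-P_t$ acts as $\frac12\alpha_t\alpha_t^{\mathsf T}$. So $\gamma$ is an eigenvalue.

For the lower bound we first work in $\cH$, following \cite{Kna,Kas}. Set $Q_t=1-\Pi_t$ and $\Lambda=\sum_tc_tQ_t$. Let $Y\in\cH$ and $x_t=\|Q_tY\|$. If $|t-t'|\geq2$, then $\langle Q_tY,Q_{t'}Y\rangle\geq0$, because the two projections commute.

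By Jordan's lemma on pairs of projections, $\cH$ is an orthogonal sum of lines and planes that are stable under $\Pi_t$ and $\Pi_{t+1}$. On the lines the two projections commute. On each plane they project onto two distinct lines, and the cosine of the angle between these is at most $1/2$ by Proposition~\ref{prop:angle}. The orthogonal complements of these two lines in the plane make the same angle. With the Cauchy--Schwarz inequality, this gives
$$
\re\langle Q_tY,Q_{t+1}Y\rangle\geq-\tfrac12x_tx_{t+1}.
$$
Therefore
$$
\|\Lambda Y\|^2\geq\sum_tc_t^2x_t^2-\sum_tc_tc_{t+1}x_tx_{t+1}
=\frac12\Big\|\sum_tc_tx_t\alpha_t\Big\|^2
\geq\gamma\sum_tc_tx_t^2=\gamma\langle Y,\Lambda Y\rangle.
$$
The last inequality holds because the Gram matrix of the independent vectors $\sqrt{c_t/2}\,\alpha_t$ has smallest eigenvalue $\gamma$. So every nonzero eigenvalue of $\Lambda$ is at least $\gamma$. By Proposition~\ref{prop:irred}, the kernel of $\Lambda$ is spanned by the constant family $Y_w=\mathrm{Id}$.

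Now let $\varphi$ be a function on $\cX$, and define $\widehat\varphi\in\cH$ by
$$
\widehat\varphi_w=\sum_T\varphi(w,T)\,p_{w,T}.
$$
By Theorem~\ref{th:GT}, this is an isometric embedding for the counting measure, and it sends the function $1$ to the family $\mathrm{Id}$.

Consider a $t$-class, with permutations $w$ and $w\tau_t$. The sum of the $p_{w,T}$ over the elements $(w,T)$ of the class is the projector $\prod_{i\neq t}\pi(w[i],\lambda^i)$ on $W_\mu$. We get the same projector with $w\tau_t$ in place of $w$. Hence $\widehat{P_t\varphi}\in\cH_t$, and so
$$
\|(1-P_t)\varphi\|=\|\widehat\varphi-\widehat{P_t\varphi}\|\geq\|Q_t\widehat\varphi\|.
$$
If $\varphi$ has mean zero, then $\widehat\varphi$ is orthogonal to $\ker\Lambda$, and
$$
\sum_tc_t\|(1-P_t)\varphi\|^2\geq\langle\widehat\varphi,\Lambda\widehat\varphi\rangle\geq\gamma\|\varphi\|^2.
$$
This proves both assertions.
\end{proof}

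\subsection{Real patterns}
\label{sec:real}

In this subsection $\kappa$ and $\lambda$ are non-increasing vectors of $\RR_{\geq0}^k$. Let $\Delta$ be the polytope of real solutions of \eqref{eq:inter}, assumed non-empty, and let $\Delta(\nu)$ be its slice of weight $\nu$. Define $\lambda^{+,t}$ by the formula of Section~\ref{sec:gen}, and let $\omega$ be the weight of this pattern. Let $\mu\in\RR^n$ be non-increasing, with $s_n(\mu)=0$ and $s_t(\mu)>0$ for $0<t<n$.

The state space is the disjoint union over $w\in S_n$ of the polytopes $\Delta(\mu_{w(1)},\dots,\mu_{w(n)})$, with normalized Lebesgue measure. The move $P_t$ is the conditional expectation given the $w[i]$ and $\lambda^i$ for $i\neq t$. The spectral gap is the best constant in the Poincar\'e inequality.

\begin{proof}[Proof of Corollary~\ref{cor:real}]
The Bender--Knuth involutions preserve volume. So the functions of $w$ used above show that the gap is at most the stated value.

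On $\Delta$, the coordinate $\lambda^t_r$ ranges from $\max(\kappa_r,\lambda_{r+n-t})$ to $\min(\lambda_r,\kappa_{r-t})$. Discard the coordinates for which these two bounds agree. In the remaining coordinates $\Delta$ has non-empty interior. Indeed, consider an inequality $x\leq y$ of \eqref{eq:inter} that involves one of them. It becomes strict if we give their upper bounds to $y$ and to all entries that \eqref{eq:inter} forces to be $\geq y$, and their lower bounds to the other entries.

The set of weights of $\Delta$ is convex and symmetric, and it contains $\omega$. So the permutations of $\mu$ lie in its interior, relative to the hyperplane $s_n=0$. It follows that our slices meet the interior of $\Delta$, and that each $\lambda^t$ with $0<t<n$ has a remaining coordinate. Eliminate one of these for each $t$ by means of the weight. The slices become polytopes with non-empty interior in some $\RR^d$. For integer data, tableaux correspond to their points in $\ZZ^d$.

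For $N$ large, take the partitions $\lfloor N\kappa\rfloor$ and $\lfloor N\lambda\rfloor$. They lead to the same discarded coordinates. Choose strictly decreasing integer weights $\mu^N$, with the correct sum, such that $\mu^N/N\to\mu$. These weights are not exceptional. After scaling by $1/N$, the corresponding slices are defined by fixed linear forms with converging right-hand sides. So the uniform measures on their lattice points converge weakly to our measure.

Let $\varphi$ be a bounded continuous function of $w$ and of the pattern. For each $t$, let $\psi_t$ be a bounded continuous function of the $w[i]$ and $\lambda^i$ with $i\neq t$. Theorem~\ref{th:rates} gives
$$
\big(1-\cos\tfrac\pi n\big)\Var(\varphi)\leq\sum_t\|\varphi-\psi_t\|_{L^2}^2
$$
for each discrete measure, and hence for the limit measure. By density, the infimum of the $t$-th term over $\psi_t$ is $\|(1-P_t)\varphi\|_{L^2}^2$. By density again, the resulting inequality extends to all $\varphi\in L^2$.
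\end{proof}

\subsection{Sampling from $\Tab(\mu)$}

We prove the first part of Corollary~\ref{cor:algo}. Tableaux are stored as patterns. By the Bender--Knuth involutions we may assume that $\mu$ is non-increasing. By the product decomposition following \eqref{eq:top}, we may assume that there is a single block.

\medskip
\noindent{\it An initial tableau.} Start from $T^+$. Suppose that the current weight $\nu\neq\mu$ is non-increasing and dominates $\mu$. Let $j$ be the first index with $\nu_j<\mu_j$, and let $i$ be the last index before $j$ with $\nu_i>\mu_i$. Set $\delta=\min(\nu_i-\mu_i,\mu_j-\nu_j)$. Then $\nu-\delta(\varepsilon_i-\varepsilon_j)$ is non-increasing, dominates $\mu$, and has more coordinates in common with $\mu$ than $\nu$ has.

To reach this weight, use Bender--Knuth involutions to bring $\nu_i$ and $\nu_j$ to consecutive places $t$ and $t+1$. The box in which $\lambda^t$ ranges contains integer points of all sizes between $|\lambda^{t-1}|+\nu_j$ and $|\lambda^{t-1}|+\nu_i$. Choose greedily one of size $|\lambda^{t-1}|+\nu_i-\delta$, and restore the order. After at most $n$ such steps we have a tableau of weight $\mu$.

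\medskip
\noindent{\it Non-exceptional weights.} To perform a move, we must choose a uniform integer point of given sum in a box of dimension $k$. This is a contingency table with two rows and $k$ columns. Dyer and Greenhill \cite{DG} sample such a table within distance $\eta'$ of uniform in time polynomial in $k$, in the logarithm of the total, and in $\log(1/\eta')$. Run the chain for the number of steps given by \eqref{eq:mix} with accuracy $\eta/2$, taking for $\eta'$ the quotient of $\eta/2$ by this number. Then reorder the weight by a sequence of Bender--Knuth involutions that depends only on $w$.

\medskip
\noindent{\it Exceptional weights.} Here $\mu$ is constant, and $s_t\geq2$ for $0<t<n$ by \eqref{eq:concave}. Each $\mu+\alpha_t$ is a permutation of $\mu'=\mu+\varepsilon_1-\varepsilon_n$. This weight has one block and is not constant, so the previous case applies to it.

Choose uniformly $t\in[n-1]$, $r\in[k]$ and $T'\in\Tab(\mu+\alpha_t)$, and decrease $\lambda^t_r$ by $1$. Reject if the result is not a tableau. If it is a tableau $T$, accept it with probability $1/d(T)$, where $d(T)$ is the number of entries of its pattern that can be individually increased by $1$. By Lemma~\ref{lem:room}, $d(T)\geq1$ for every $T\in\Tab(\mu)$. So each $T$ is produced with the same probability $1/((n-1)kK(\mu'))$. As $K(\mu')\leq K(\mu)$ by \eqref{eq:crystal}, a trial succeeds with probability at least $1/(nk)$. It suffices to make $O(nk\log(2/\eta))$ trials, each with a correspondingly smaller sampling error, and to return the initial tableau if they all fail.

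\subsection{Approximation of $K(\mu)$}

We now prove the second part of Corollary~\ref{cor:algo}, by writing $K(\mu)$ as a product of ratios as in \cite{JVV}. Let $\nu\neq\omega$ be non-increasing with $K(\nu)>0$, and set
$$
\delta=\big\lceil D(\nu)/(nk)^2\big\rceil,\qquad
\beta_t=K(\nu+\delta\alpha_t)/K(\nu).
$$
By Lemma~\ref{lem:room}, every $T\in\Tab(\nu)$ has an entry $\lambda^t_r$ that can be increased by $\delta$. The resulting tableau and the pair $(t,r)$ determine $T$. Hence $k\sum_t\beta_t\geq1$, and $\max_t\beta_t\geq1/(nk)$.

By \eqref{eq:crystal}, $\beta_t$ is the probability that $h_t(T)\geq\delta$ for a uniform $T\in\Tab(\nu)$. We can thus estimate all the $\beta_t$ by sampling. Choose the index $t$ with the largest estimate, and replace $\nu$ by the non-increasing rearrangement of $\nu+\delta\alpha_t$. This decreases $D$ by at least $\delta$.

Start from $\nu=\mu$. Since $D(\mu)\leq n|\lambda|$, we reach $\omega$ after at most
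$$
M=1+\big\lceil(nk)^2\ln(n|\lambda|+1)\big\rceil
$$
stages. As $K(\omega)=1$, the number $K(\mu)$ is the inverse of the product of the chosen ratios.

By Hoeffding's inequality, polynomially many samples ensure that, with probability at least $3/4$, all the estimates have additive error at most $\eta/(8Mnk)$. In that event each chosen ratio is at least $1/(2nk)$, and so is known with relative error at most $\eta/(4M)$. The inverse of the product of the estimates then lies between $(1-\eta)K(\mu)$ and $(1+\eta)K(\mu)$. If a chosen estimate is zero, which is impossible in that event, we stop with an arbitrary answer. This ends the proof of Corollary~\ref{cor:algo}.

\section{Related questions}
\label{sec:questions}

\subsection{Exceptional weights}

The hypothesis on $\mu$ enters the proof of Theorem~\ref{th:rates} only through Proposition~\ref{prop:irred}. For an arbitrary weight, the same proof shows that $\sum_tc_t(1-P_t)$ has at most $\dim\cC(\mu)$ eigenvalues smaller than $\gamma$, counting the eigenvalue $0$.

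Some hypothesis is needed in Proposition~\ref{prop:irred}. Take $\kappa=\emptyset$, $\mu$ constant, and $\lambda$ the highest weight of a self-dual $\mathfrak{sl}_n$-module. The Chevalley involution then acts on $W_\mu$ and commutes with the $\Omega_{ij}$. For $n\geq4$ and most such $\lambda$, it is not a scalar \cite{MTL}. This is an obstruction to our method, but Corollary~\ref{cor:real} suggests that it does not affect the chain.

\begin{conj}
Theorem~\ref{th:rates} also holds for exceptional weights.
\end{conj}

\subsection{Littlewood--Richardson tableaux}

One can ask for an analogue of Theorem~\ref{th:gap} for Littlewood--Richardson tableaux, or equivalently for hives. Our proof compares the bases of one space that are attached to the $n!$ orderings of the letters. The lattice word condition singles out one ordering, and we do not know what should replace the other bases.

\begin{thebibliography}{FQW26}

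\bibitem[Bac94]{Bac} R. Bacher.
Valeur propre minimale du laplacien de Coxeter pour le groupe sym\'etrique.
{\it J. Algebra} 167 (1994).

\bibitem[BK72]{BK} E. A. Bender and D. E. Knuth.
Enumeration of plane partitions.
{\it J. Combin. Theory Ser. A} 13 (1972).

\bibitem[BS17]{BS} D. Bump and A. Schilling.
{\it Crystal Bases: Representations and Combinatorics}.
World Scientific, 2017.

\bibitem[Cap08]{Cap} P. Caputo.
On the spectral gap of the Kac walk and other binary collision processes.
{\it ALEA} 4 (2008).

\bibitem[CL26]{CL} X. Chen and K. Liu.
An FPRAS for counting common bases of two matroids.
arXiv:2610.06724.

\bibitem[CLR10]{CLR} P. Caputo, T. M. Liggett and T. Richthammer.
Proof of Aldous' spectral gap conjecture.
{\it J. Amer. Math. Soc.} 23 (2010).

\bibitem[DG00]{DG} M. Dyer and C. Greenhill.
Polynomial-time counting and sampling of two-rowed contingency tables.
{\it Theoret. Comput. Sci.} 246 (2000).

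\bibitem[FQW26]{FQW} W. Fu, Q. Qin and G. Wang.
Spectral gap for the binary fixed-margin swap chain.
arXiv:2606.22636.

\bibitem[FS25]{FS} M. Faldet and C. Shonkwiler.
Sampling finite unit norm tight frames using symplectic geometry.
arXiv:2505.22847.

\bibitem[JVV86]{JVV} M. Jerrum, L. Valiant and V. Vazirani.
Random generation of combinatorial structures from a uniform distribution.
{\it Theoret. Comput. Sci.} 43 (1986).

\bibitem[Kas11]{Kas} M. Kassabov.
Subspace arrangements and property T.
{\it Groups Geom. Dyn.} 5 (2011).

\bibitem[Kna88]{Kna} S. Knabe.
Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets.
{\it J. Statist. Phys.} 52 (1988).

\bibitem[LZ26]{LZ} J. Leake and Z. Zhang.
Bounding and approximating Kostka numbers.
arXiv:2611.14322.

\bibitem[Moc06]{Moc} T. Mochizuki.
Kobayashi--Hitchin correspondence for tame harmonic bundles and an application.
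{\it Ast\'erisque} 309 (2006).

\bibitem[Mol06]{Mol} A. I. Molev.
Gelfand--Tsetlin bases for classical Lie algebras.
In {\it Handbook of Algebra}, vol.~4, Elsevier, 2006.

\bibitem[Mol07]{MolY} A. I. Molev.
{\it Yangians and Classical Lie Algebras}.
American Mathematical Society, 2007.

\bibitem[MTL05]{MTL} J. J. Millson and V. Toledano Laredo.
Casimir operators and monodromy representations of generalised braid groups.
{\it Transform. Groups} 10 (2005).

\bibitem[Nar06]{Nar} H. Narayanan.
On the complexity of computing Kostka numbers and Littlewood--Richardson coefficients.
{\it J. Algebraic Combin.} 24 (2006).

\bibitem[Ope26a]{OAI} OpenAI.
Exact uniform sampling of contingency tables with arbitrary margins; An FPRAS for cell-bounded contingency tables.
Preprints, \url{github.com/openai/math}, 2026.

\bibitem[Ope26b]{OAI2} OpenAI.
Approximate counting of common bases of two matroids.
Preprint, \url{github.com/openai/math}, 2026.

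\bibitem[Spe14]{Spe} D. E. Speyer.
Schubert problems with respect to osculating flags of stable rational curves.
{\it Algebr. Geom.} 1 (2014).

\bibitem[Wil04]{Wil} D. B. Wilson.
Mixing times of lozenge tiling and card shuffling Markov chains.
{\it Ann. Appl. Probab.} 14 (2004).

\end{thebibliography}

\end{document}
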